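# Doubly Logarithmic Approximability of Metric Labeling on Trees by a Truncated Rounding

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study metric labeling when the $k$ labels form an arbitrary weighted tree. Paths can be solved exactly, and stars and hierarchically well-separated trees admit constant factors. For general trees, the best known ratio has been the $O(\log k)$ that holds for every metric. We give a polynomial-time $O((\log\log k)^2)$-approximation, which extends to truncated tree metrics. We also prove that the earthmover relaxation has integrality gap $\Omega(\log\log k)$ on trees, so a constant factor is NP-hard under the Unique Games Conjecture. The approximability of the problem is therefore $(\log\log k)^{\Theta(1)}$. In contrast, the integrality gap is already $\Theta(\log k)$ when the labels form a two-dimensional grid.

## 1 Introduction

Metric labeling was introduced by Kleinberg and Tardos (2002) as a model of classification with pairwise relationships. Each vertex of a graph receives a label and pays an assignment cost. Each edge pays in proportion to the distance between the labels of its endpoints. The problem contains multiway cut, $0$-extension, and maximum a posteriori inference in Markov random fields with metric potentials.

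Its difficulty depends on the geometry of the labels. In this article we consider tree metrics, which describe labels arranged in a hierarchy. The graph and the assignment costs are arbitrary.

### 1.1 Literature review and contributions

For general metrics the problem is well understood. The algorithm of Kleinberg and Tardos (2002), with the embedding of Fakcharoenphol et al. (2004), has ratio $O(\log k)$. The same bound holds relative to the earthmover relaxation of Chekuri et al. (2004), and Karloff et al. (2006) prove a matching integrality gap. Manokaran et al. (2008) turn such gaps into hardness under the Unique Games Conjecture (UGC).

Several special trees are much easier. The relaxation is exact on paths, and its gap is at most $2+\sqrt2$ for the truncated line (Chekuri et al., 2004), improving the ratio $4$ of Gupta and Tardos (2000). Constant factors are known for hierarchically well-separated trees (Kleinberg and Tardos, 2002) and weighted stars (Kuroki and Matsui, 2018). For $0$-extension, a constant factor is known even for planar metrics (Archer et al., 2004). These results suggest a question: *does metric labeling admit a constant factor on every tree metric?*

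As far as we know, neither an $o(\log k)$ upper bound nor a superconstant lower bound was available. The usual tools give neither. Even a path requires stretch $\Omega(\log k)$ to embed into random well-separated trees. Meanwhile, the earthmover distance over a tree embeds isometrically into $\ell_1$ (Charikar, 2002), so non-embeddability gives no lower bound.

Our contributions are the following.

- We answer the question negatively for the relaxation, and for all polynomial-time algorithms assuming the UGC and $\mathrm P\ne\mathrm{NP}$.
- We improve the ratio on trees from $O(\log k)$ to $O((\log\log k)^2)$.
- We show that the logarithmic gap cannot be improved on the planar grid.

The proofs use several established ideas. The algorithm builds on quantile rounding (Chekuri et al., 2004), exponential clocks (Buchbinder et al., 2013) and heavy paths (Sleator and Tarjan, 1983). Discounting short segments of a path decomposition is borrowed from the tree embeddings of Matoušek (1999). The lower bound for trees uses recursive edge replacement, as in the diamond graphs of Gupta et al. (2004). Cycles of distributions also obstruct simultaneous couplings in Li and Anantharam (2019).

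### 1.2 Framework

An instance consists of a graph $(V,E)$ with weights $w_e\ge0$, a metric space $(X,d)$ with $k$ points, and costs $c(v,x)\ge0$. The goal is to compute
$$\mathrm{OPT}=\min_{f:V\to X}\ \sum_v c(v,f(v))+\sum_{uv\in E}w_{uv}\,d(f(u),f(v)).$$
For distributions $\mu,\nu$ on $X$, let $W(\mu,\nu)$ be the minimum of $\mathbb E\,d(x,y)$ over all their couplings. The earthmover relaxation assigns a distribution to each vertex:
$$\mathrm{LP}=\min_{(\mu_v)}\ \sum_{v,x}c(v,x)\mu_v(x)+\sum_{uv\in E}w_{uv}\,W(\mu_u,\mu_v).$$
This is a linear program of polynomial size. The integrality gap of the instance is $\mathrm{OPT}/\mathrm{LP}$.

An *$(\alpha,\beta)$-rounding* is a random map $F$ from distributions on $X$ to $X$ such that, for all $\mu,\nu$ and $x$,
$$\mathbb P\{F(\mu)=x\}\le\alpha\,\mu(x),\qquad \mathbb E\,d(F(\mu),F(\nu))\le\beta\,W(\mu,\nu).$$
Applying the same $F$ to every $\mu_v$ gives expected cost at most $\max(\alpha,\beta)\,\mathrm{LP}$.

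**Example 1 (Line and quantiles).** If $X\subset\mathbb R$, returning the $s$-quantile of $\mu$ for a uniform $s\in[0,1]$ is a $(1,1)$-rounding.

**Example 2 (Uniform metric and clocks).** Let $\mathcal E_x$ be independent standard exponential variables, and return the minimizer of $\mathcal E_x/\mu(x)$. For any measure $\mu$ of total mass $m>0$, the winner is $x$ with probability $\mu(x)/m$. Adding mass $t$ to one point changes the winner with probability at most $t/(m+t)$.

A tree metric is the path metric of a positively weighted tree, restricted to $k$ of its nodes. After unnecessary nodes are suppressed, the tree has at most $2k$ nodes. A rounding never returns a node of mass zero, so we may assume that $X$ is the whole tree.

### 1.3 Organization and notations

Section 2 describes the rounding. Section 3 states its guarantee and the lower bounds, and Section 4 discusses what remains open. All proofs are in the appendix.

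Logarithms are to base $2$ unless indicated, and $k\ge16$. We write $|I|$, $|e|$ and $|x|$ for the length of an interval, an edge and a word. The letter $C$ denotes an absolute constant whose value may change. A *move of size $t$* transfers mass $t$ from one point to another. Throughout,
$$A=\lceil\log\log k\rceil,\qquad B=4A,\qquad q=\lfloor\log k\rfloor+1.$$

## 2 Methodology

Quantile rounding fails on a path with pendant edges, because mass travelling along the path is charged for every pendant edge it passes. We therefore add a second random coordinate. Mass is laid out in a unit square, with each pendant mass spread in a layer above the nearby mass of smaller scale. We then truncate the square by discarding a thin band at the bottom. Anything buried under many layers falls into this band and has no influence on the output.

### 2.1 Combs

A *comb* is a set of at most $k$ items. Item $i$ has a position $p_i\in[0,H]$ and a leg $\ell_i\in[0,H]$. Each occupied position carries exactly one item with leg $0$, called a *base item*. Distinct items are at distance
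$$D(i,j)=|p_i-p_j|+\ell_i+\ell_j.$$
We identify item $i$ with the vector $(p_i,\ell_i\mathbf e_i)$, and a point $y$ of the line with $(y,0)$. Then $D$ is the $\ell_1$ distance.

**Cells.** We first draw a hierarchy of intervals, independently of the distribution to be rounded. The root $[0,H]$ holds all items. A cell holding at most one item is a leaf. In any other cell $I$, the items with $\ell_i\ge|I|/(2B)$ *stop*. The remaining items are passed, according to position, to $B$ children $J_1,\dots,J_B$.

To form the children, take the $B-1$ points dividing $I$ equally, and centre a window of length $|I|/(2B)$ at each. Remove from the windows every gap between consecutive occupied positions that is shorter than $|I|/(4Bk)$. Draw one cut uniformly from what remains of each window.

At least half of each window remains, so the cuts have density at most $4B/|I|$. Moreover,
$$\frac{|I|}{2B}\le|J_a|\le\frac{3|I|}{2B}\le\frac{|I|}2.\tag{1}$$
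In particular, every item held by a cell has leg at most the length of that cell.

**Layouts.** A *strip* of width $w$ from $y$ to $y'$ is a vector-valued function $Q(s,u)$ on $\mathbb R\times(0,1]$ that equals $y$ for $s<0$ and $y'$ for $s\ge w$. If a strip $Q'$ starts at $y'$, the concatenation of $Q$ and $Q'$ is
$$Q(s,u)+Q'(s-w,u)-y'.\tag{2}$$

Let $\mu$ be a nonnegative measure on the items, and let $M_I$ be the mass held by $I$. We define a strip $Q_I$ of width $M_I$ from the left endpoint of $I$ to its right endpoint. For a leaf, $Q_I$ equals its item when $0\le s<M_I$.

For any other cell, let $m$ be the mass that stops there. Choose a stopping item $z$ by the clocks of Example 2. If $m=0$, let $z$ be any item held by $I$. Put
$$\kappa_a=\min\{1,\,2^{a-A},\,2^{B+1-a-A}\},\qquad S=\sum_{a=1}^B\kappa_aM_{J_a},$$
$$\gamma=\min\{1,m/S\},\qquad g=m-\gamma S,\qquad o_a=\gamma\kappa_a,\qquad r_a=\frac1{1+o_a},$$
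with $0/0=0$ and $m/0=\infty$ for $m>0$.

*Block $a$* is a strip of width $(1+o_a)M_{J_a}$ between the endpoints of $J_a$. Within this width it equals
$$Q_{J_a}(r_as,\,u/r_a)\ \text{ if }u\le r_a,\qquad z\ \text{ if }u>r_a.$$
The *column* is one further block, of width $g$. It starts and ends at the middle cut and equals $z$ within its width. The layout $Q_I$ is the concatenation of blocks $1,\dots,B/2$, the column, and blocks $B/2+1,\dots,B$.

Each child is inserted by an area-preserving map. The region given to $z$ is called the *layer* of $I$, and its area is $\gamma S+g=m$.

**Truncation.** Fix $\eta\in(0,1/4]$ and draw $(s,u)$ uniformly from $[0,1)\times(\eta,1]$. For a probability distribution $\mu$, return $\Phi(\mu)=Q_{[0,H]}(s,u)$. The cells, the clocks and the point $(s,u)$ are shared by all $\mu$.

### 2.2 General trees

Root the tree, and join each non-leaf node to a child with the largest subtree. This partitions the nodes into heavy paths, and every path from the root meets at most $q$ of them. For $x$ outside the root's heavy path, let $\operatorname{run}(x)$ be the distance from $x$ to the parent of the top node of its heavy path.

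We split the tree recursively into connected *pieces*, starting from the whole tree. The *spine* of a piece $P$ is its intersection with the heavy path of its top node. Let $H_P$ be the largest distance from the top node within $P$, and let $\delta_P(x)$ be the distance from $x$ to the spine.

A node $x$ off the spine is *eligible* if $\delta_P(x)\le8q\operatorname{run}(x)$. Let $\tilde\delta_P(x)$ be the total length of those edges between the spine and $x$ whose lower endpoint is eligible. It is positive by Lemma 5 below. Draw $U_P$ uniformly from $[0,1)$ and give $x$ the band index
$$\lfloor U_P+\log_{7/6}\tilde\delta_P(x)\rfloor .$$
Delete the spine and all edges joining different bands. The remaining components are the children of $P$.

The piece $P$ defines a comb with $H=H_P$. Each spine node is a base item, positioned at its distance from the top. Each child $P'$ is an item at the position of its nearest spine node, with leg $\ell_{P'}=\max_{x\in P'}\delta_P(x)$.

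For a distribution $\mu$ on $P$, define $F_P(\mu)$ by applying the comb rounding to the masses of these items. If it returns a spine node, output that node. If it returns a child $P'$, output $F_{P'}(\mu(\cdot\mid P'))$. Different pieces use independent randomness. Given $\varepsilon\in(0,1]$, we take $\eta=\varepsilon/(4q)$ everywhere.

### 2.3 Computation aspects

The pieces are nested at most $q$ deep. By (1), the depth of each cell hierarchy is polynomial in the bit length of the input, and each of its levels has at most $k$ non-leaf cells. Evaluating a layout at $(s,u)$ follows a single chain of cells. The rounding therefore uses polynomially many arithmetic operations and draws of uniform or exponential variables.

## 3 Theory

We begin with the guarantee for combs.

**Proposition 1 (Comb rounding).** *We have $\mathbb P\{\Phi(\mu)=i\}\le\mu(i)/(1-\eta)$. If $\nu$ arises from $\mu$ by a move of size $t$ between items $i$ and $j$, then $\mathbb E\,D(\Phi(\mu),\Phi(\nu))$ is at most*

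1. *$CtH$ in all cases;*
2. *$CtB\max(\ell_i,\ell_j)$ if $p_i=p_j$;*
3. *$CtB\log(2/\eta)\,|p_i-p_j|$ if $i$ and $j$ are base items at consecutive positions.*

The dependence on $\eta$ is only logarithmic. We can therefore make the marginals accurate enough to survive $q$ levels of recursion.

**Theorem 1 (Upper bound).** *For every tree metric on $k$ points and every $\varepsilon\in(0,1]$, the procedure of Section 2 is a $(1+\varepsilon,\beta)$-rounding with*
$$\beta\le C\,\log\log k\cdot\log\frac{\log k}{\varepsilon}.$$
*In particular, metric labeling on tree metrics has a randomized polynomial-time algorithm of expected cost $O((\log\log k)^2)\cdot\mathrm{LP}$.*

Some doubly logarithmic loss is unavoidable.

**Theorem 2 (Lower bound).** *For every $k$ there is an instance whose labels form a tree with $k$ nodes and whose integrality gap is $\Omega(\log\log k)$.*

The obstruction is that two halves of a distribution can exchange places at a branching of the tree without meeting. A label that follows one half must then jump. The proof forces such jumps at many scales, while the relaxation pays only once.

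To deduce hardness, we use the theorem of Manokaran et al. (2008). It states that if an instance over a fixed metric $(X,d)$ has integrality gap $\rho$, then under the UGC it is NP-hard to approximate metric labeling over $(X,d)$ within any fixed factor below $\rho$. A proof of the UGC has recently been announced (OpenAI, 2026). We keep it as a hypothesis.

**Corollary 1 (Hardness).** *Under the UGC, for every sufficiently large fixed $k$, metric labeling on $k$-point tree metrics is NP-hard to approximate within $\Omega(\log\log k)$.*

### 3.1 Specific label metrics

We now examine how far Theorem 1 extends beyond trees.

#### 3.1.1 Truncated tree metrics

A truncated penalty limits the influence that very different labels have on each other. The next result covers the tree analogue of the truncated line.

**Corollary 2 (Truncated trees).** *Theorem 1 also holds for the metric $\min(d,\tau)$, where $d$ is a given tree metric and $\tau>0$.*

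Theorem 2 applies to this class as well, since $\tau$ may exceed the diameter.

#### 3.1.2 The planar grid

Two-dimensional labels arise when each vertex is assigned a displacement in an image.

**Theorem 3 (Planar grid).** *Let $X=\{1,\dots,N\}^2$ with the Euclidean or $\ell_1$ distance, and let $k=N^2$. The worst-case integrality gap over $X$ is $\Theta(\log k)$. Under the UGC, for every sufficiently large fixed $N$, approximation within $\Omega(\log k)$ is NP-hard.*

For roundings with exact marginals, the bound $\beta=\Omega(\log k)$ follows from the $L_1$ non-embeddability theorem of Gartland and Ostrovskii (see Gartland et al., 2026). An integrality gap must also defeat roundings that distort the marginals. Our proof applies to every rule that merely returns a point of the support.

## 4 Discussion

The worst-case integrality gap on tree metrics, and under the UGC the best approximation ratio, lies between $\Omega(\log\log k)$ and $O((\log\log k)^2)$. We have not determined the exponent. In Proposition 1, one factor comes from the slope of the weights $\kappa_a$ and the other from the depth of the truncation. It would be interesting to know whether one of them can be removed.

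## Appendix A. Proofs of the Theoretical Results

### A.1 Proof of Proposition 1

For two strips with the same endpoints, put
$$\Delta(Q,Q')=\int_0^1\!\!\int_{\mathbb R}\|Q(s,u)-Q'(s,u)\|_1\,ds\,du.$$
Let $\operatorname{Var}(Q)$ be the total variation of $Q(\cdot,u)$, integrated over $u$. Shifting $Q$ horizontally by $t$ costs at most $|t|\operatorname{Var}(Q)$ in $\Delta$. By (2), the costs of changing or shifting parts of a concatenation can be added. An item held by $I$ is within $2|I|$ of every point of $I$, and within $3|I|$ of every other item held by $I$.

Call $(\gamma,g)\in[0,1]\times[0,\infty)$ *admissible* if $g=0$ or $\gamma=1$. The pair used in Section 2.1 is admissible. As intermediate objects, we also assemble $Q_I$ from the layouts of the children using other admissible pairs.

In the next four lemmas the cells are fixed, and expectations are over the clocks.

**Lemma 1 (Variation).** *For every admissible pair, $\operatorname{Var}(Q_I)\le32|I|$, and every concatenation of consecutive blocks has $\operatorname{Var}\le36|I|$. For each $s$, the total variation of $Q_I(s,\cdot)$ is at most $6|I|$.*

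**Lemma 2 (Retuning).** *With $z$ and the children fixed, changing the admissible pair costs at most $C|I|$ times the change in the area of the layer.*

**Lemma 3 (Insertion).** *Let $Q'_I$ be the layout after mass $t$ is added to an item $i$ held by $I$.*

*(a) We have $\mathbb E\,\Delta(Q_I,Q_I')\le Ct|I|$.*

*(b) If $i$ is a base item within $\delta$ of the right endpoint of $I$, then $\mathbb E\,\Delta(Q_I,Q_I')\le Ct(2^{-A}|I|+B\delta)$. The same holds at the left endpoint if the two layouts are aligned at their right ends.*

**Lemma 4 (Transfer).** *Let $i,j$ be base items in different children of $I$, with $p_j-p_i=\delta>0$ and $i$ in $J_a$. Let $Q_I'$ be the layout after a move of size $t$ from $i$ to $j$. With $o_a$ evaluated before the move,*
$$\mathbb E\,\Delta(Q_I,Q'_I)\le Ct\big(B\delta+(o_a+2^{-A})|I|\big).$$

We first deduce the proposition. Each layer has area equal to the mass stopping at its cell, and the clocks divide this area in proportion to $\mu$. Hence item $i$ occupies expected area $\mu(i)$ in the unit square. This gives the bound on the marginals.

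A cell $I$ occupies a rectangle of the square with vertical range $(0,R_I]$, where $R_I$ is the product of the factors $r_a$ leading to $I$. On this rectangle, the root layout is an area-preserving image of $Q_I$. A move between two items held by $I$ changes nothing outside the rectangle. Therefore, given the cells,
$$\mathbb E\,D(\Phi(\mu),\Phi(\nu))\le\tfrac43\,\mathbf 1\{R_I>\eta\}\ \mathbb E\,\Delta(Q_I,Q'_I).\tag{3}$$
A move is a removal followed by an insertion, so Lemma 3(a) at the root proves part 1. For part 2, let $I$ be the last cell holding both items. One of them stops there, so $|I|\le2B\max(\ell_i,\ell_j)$, and Lemma 3(a) applies again.

For part 3, we may assume that the move is from $i$ to $j$ and that $\delta=p_j-p_i>0$. Let $I_0\supset I_1\supset\cdots$ be the non-leaf cells holding $i$. Under $\mu$, write $R_n=R_{I_n}$, and let $o^{(n)}$ be the value $o_a$ of the child of $I_n$ holding $i$. Let $G_n$ be the event that $I_n$ holds $j$ and separates it from $i$. By (3) and Lemma 4, the expected distance is at most
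$$Ct\Big(B\delta+\mathbb E\sum_n\mathbf 1_{G_n}\mathbf 1\{R_n>\eta\}\,(o^{(n)}+2^{-A})\,|I_n|\Big).\tag{4}$$

Let $\mathcal F_n$ be generated by the cuts of $I_0,\dots,I_{n-1}$. It determines $I_n$ and $R_n$. The density bound on the cuts gives
$$\mathbb P(G_n\mid\mathcal F_n)\le4B\delta/|I_n|.$$
Short gaps are never cut, so this probability vanishes unless $\delta\le|I_n|\le4Bk\delta$. That condition holds for at most $1+\log(4Bk)\le C2^A$ values of $n$. Thus the terms with $2^{-A}$ contribute at most $CB\delta$ to the sum in (4).

Given $\mathcal F_n$, each item passed on by $I_n$ can land in only two consecutive children. Its weight $\kappa_a$ therefore varies by a factor of at most $2$ over all outcomes of the cuts. The same is then true of $S$ and of $\gamma$. It follows that $o^{(n)}\le4\,\mathbb E(o^{(n)}\mid\mathcal F_n)$ for every outcome. The remaining terms of the sum hence contribute at most
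$$16B\delta\ \mathbb E\sum_n\mathbf 1\{R_n>\eta\}\,o^{(n)}.$$
Finally, $R_0=1$, $R_{n+1}=R_n/(1+o^{(n)})\ge R_n/2$, and $o\le\log(1+o)$ on $[0,1]$. The last sum therefore telescopes to at most $\log(2/\eta)$. This proves part 3. ∎

#### A.1.1 Proof of Lemma 1

We use induction from the leaves, where $\operatorname{Var}(Q_I)\le3|I|$ and the vertical sections are constant.

Fix $u$. The weights $\kappa_a$ are unimodal, and the column lies among those equal to $1$. So the blocks showing $z$ at height $u$ are consecutive, and together they have variation at most $4|I|$. Such blocks exist only on a set of heights of measure at most $\gamma$, because $g>0$ forces $\gamma=1$. Consequently,
$$\operatorname{Var}(Q_I)\le\sum_ar_a\operatorname{Var}(Q_{J_a})+4\gamma|I|.$$
At least $B/2$ children have $\kappa_a=1$. They satisfy $1-r_a\ge\gamma/2$, and by (1) their total length is at least $|I|/4$. Hence the right side is at most $32(1-\gamma/8)|I|+4\gamma|I|=32|I|$.

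Restricting to consecutive blocks adds at most two end jumps, each of size at most $2|I|$. A vertical section is either constant or a rescaled section of a child followed by $z$. Its variation is therefore at most $6|J_a|+3|I|\le6|I|$. ∎

#### A.1.2 Proof of Lemma 2

Any two admissible pairs are comparable, so assume $\gamma\le\gamma'$ and $g\le g'$. No block narrows, and the increases in width sum to the change in the area of the layer.

Replace the blocks from left to right. If a block widens by $\omega$, shifting the old blocks on its right costs at most $36|I|\omega$. It remains to bound the change in the block itself by $C|I|\omega$. This is immediate for the column.

For any other block, let $Q$ be the layout of the child and $M$ its mass. Let the parameters change from $(o,r)$ to $(o',r')$. Then $\omega=(o'-o)M$ and $0\le r-r'\le o'-o$, and both widths are at most $2M$. Heights $u>r$ contribute at most $2|I|\omega$. Heights in $(r',r]$ contribute at most $3|I|\cdot2M(r-r')\le6|I|\omega$.

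For $u\le r'$, compare $Q(rs,u/r)$ with $Q(r's,u/r')$ through $Q(r's,u/r)$. The first step displaces each horizontal jump by at most $\omega$, so it costs at most $32|I|\omega$. The second displaces each vertical jump by at most $r-r'$, so it costs at most $6|I|\cdot2M(r-r')\le12|I|\omega$. ∎

#### A.1.3 Proof of Lemma 3

(a) For a leaf, the cost is at most $2t|I|$.

Suppose that $i$ stops at $I$. First update $z$. By Example 2, this has expected cost at most $3|I|\,mt/(m+t)\le3t|I|$. Then retune, at cost $Ct|I|$.

Suppose instead that $i$ is passed to $J_a$. Update this child while keeping $(\gamma,g,z)$ fixed. The child is inserted by an area-preserving map, so block $a$ changes by at most
$$\Delta(Q_{J_a},Q'_{J_a})+2o_at|I|.\tag{5}$$
The blocks on its right shift by at most $2t$. The layer now has area $m+o_at$, so retuning costs at most $Co_at|I|$. Altogether,
$$\Delta(Q_I,Q_I')\le\Delta(Q_{J_a},Q'_{J_a})+Ct|I|.$$
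These costs sum geometrically by (1).

(b) If $|I|\le2B\delta$, use (a). If $I$ is a leaf, the cost is at most $t\delta$. Otherwise $i$ is passed to the last child, by (1). No block lies to its right, and $o_B\le2^{1-A}$. The preceding argument gives
$$\Delta(Q_I,Q_I')\le\Delta(Q_{J_B},Q'_{J_B})+C2^{-A}t|I|,$$
and we again sum geometrically. The statement for the left endpoint follows by reflection. ∎

#### A.1.4 Proof of Lemma 4

If the two children are not adjacent, then $|I|\le2B\delta$. If a column of positive width lies between them, then $o_a=1$. In both cases, two applications of Lemma 3(a) suffice.

Otherwise $j$ lies in $J_{a+1}$, and both items are within $\delta$ of the cut between the two children. Update both children while keeping $(\gamma,g,z)$ fixed. The total width of their blocks changes by $\omega=(o_{a+1}-o_a)t$. Since $o_{a+1}\le2o_a$, we have $|\omega|\le o_at$.

Compare the two versions of block $a$ aligned at their left ends. Shift block $a+1$ and everything after it by $\omega$. Then compare the two versions of block $a+1$ aligned at their right ends. By (5), Lemma 3(b) and Lemma 1, the expected total cost is at most
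$$Ct(2^{-A}|I|+B\delta)+2(o_a+o_{a+1})t|I|+36|I||\omega|.$$
The layer now has area $m+\omega$, so retuning costs at most $C|I||\omega|$. ∎

### A.2 Proof of Theorem 1

For a tree edge $e$ with lower endpoint $x$, let $P(e)$ be the last piece containing both endpoints. Put $\Lambda(e)=\delta_{P(e)}(x)$.

**Lemma 5 (Pieces).** *For $x$ off the spine of $P$, we have $\frac78\delta_P(x)\le\tilde\delta_P(x)\le\delta_P(x)$. If $x$ lies in the child $P'$, then*
$$\delta_{P'}(x)\le\tfrac14\delta_P(x),\qquad \ell_{P'}\le\tfrac43\delta_P(x),\qquad H_{P'}\le\tfrac14\ell_{P'}\le\tfrac14H_P.$$
*Moreover, $\mathbb E\,\Lambda(e)\le C|e|\log(8q)$ for every edge $e$.*

Fix the pieces. The spines of the successive pieces containing $x$ lie on distinct heavy paths between the root and $x$, so there are at most $q$ of them. By Proposition 1, any node or piece is reached with probability at most $(1-\eta)^{-q}\le1+\varepsilon$ times its mass. This proves the bound on the marginals.

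We next claim that, for an absolute constant $K$,
$$\mathbb E\,d(F_P(\mu),F_P(\nu))\le KH_P\,\mathrm{TV}(\mu,\nu),\tag{6}$$
where $\mathrm{TV}$ is the total variation distance. We use induction on the pieces. By the triangle inequality, it suffices to treat a move of size $t$ between two nodes $x$ and $y$.

Nodes in distinct items $i,j$ are at distance at most $D(i,j)$. A child $P'$ is selected under both distributions with probability at most $\frac43\min(\mu(P'),\nu(P'))$. Its two conditional distributions agree unless it contains $x$ or $y$. In that case, their total variation distance is at most $t/\max(\mu(P'),\nu(P'))$. Writing $\Phi$ for the comb rounding of $P$, the induction hypothesis gives
$$\mathbb E\,d(F_P(\mu),F_P(\nu))\le\mathbb E\,D(\Phi(\mu),\Phi(\nu))+\tfrac43Kt\sum_{P'\cap\{x,y\}\ne\emptyset}H_{P'}.\tag{7}$$
By Proposition 1(1) and Lemma 5, this is at most $(C+\frac23K)H_Pt$. Taking $K=3C$ proves (6).

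Now consider a move of size $t$ across a tree edge $e$, and let $P=P(e)$. All choices made above $P$ are unaffected. The piece is reached with probability at most $2\mu(P)$, and the conditional move has size $t/\mu(P)$. There are two cases.

- If $e$ lies on the spine of $P$, Proposition 1(3) bounds the expected distance by $CtB\log(2/\eta)|e|$.
- Otherwise its endpoints lie in distinct items with the same position and with legs at most $\frac43\Lambda(e)$. Then (7), Proposition 1(2) and Lemma 5 give the bound $CtB\Lambda(e)$.

Averaging over the pieces, the move costs at most
$$Ct|e|\,B\big(\log(2/\eta)+\log(8q)\big)\le Ct|e|\,B\log(8q/\varepsilon).$$
For general $\mu$ and $\nu$, take an optimal coupling and carry each parcel of mass along its tree path, one edge at a time. The quantities $t|e|$ sum to $W(\mu,\nu)$, and the triangle inequality completes the proof. ∎

#### A.2.1 Proof of Lemma 5

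Consider one heavy path met between the spine and $x$, and let $y$ be its lowest ineligible node on this route. The omitted edges whose lower endpoints lie on this heavy path have total length at most $\operatorname{run}(y)<\delta_P(x)/(8q)$. Summing over at most $q$ heavy paths gives the first claim.

Let $x_0$ be the top node of $P'$. Since $x_0$ and $x$ share a band,
$$\delta_P(x_0)\ge\tilde\delta_P(x_0)\ge\tfrac67\tilde\delta_P(x)\ge\tfrac34\delta_P(x).$$
Thus $d(x_0,x)\le\delta_P(x)/4$ for every $x\in P'$, and the three displayed inequalities follow.

Let $e$ have endpoints $y$ and $x$, with $x$ the lower one. Outcomes with $\Lambda(e)\le2|e|$ contribute at most $2|e|$ to the expectation. Now condition on a piece $P$ that contains $e$ and has $\delta_P(x)>2|e|$. Then $y$ is off the spine, and $\tilde\delta_P(y)\ge\frac7{16}\delta_P(x)$.

If $x$ is ineligible, both endpoints lie in the same band. Otherwise they are separated with probability at most
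$$\log_{7/6}\frac{\tilde\delta_P(x)}{\tilde\delta_P(y)}\le\frac{C|e|}{\delta_P(x)}.$$
Each piece in which $x$ is eligible therefore contributes at most $C|e|$.

In any such piece, $\operatorname{run}(x)\le\delta_P(x)\le8q\operatorname{run}(x)$. The lower bound holds because the heavy path of $x$ is not that of the spine. Since $\delta_P(x)$ falls by a factor of at least $4$ at each level, there are at most $1+\log_4(8q)$ such pieces. ∎

### A.3 Proof of Theorem 2

Fix $L\ge1$ and put $h=3^L$. Let $T$ be the binary tree of words of length at most $h$, with unit edges. A *pattern* is a string over $\{0,1,*\}$. It stands for the uniform distribution on the words that match it, where $*$ matches either letter. We write $[\psi,\psi']$ for the equal mixture of two patterns.

**The network.** For $\sigma\in\{0,1,*\}$ and $j\ge0$, we define a weighted graph $N_j(\sigma)$ with a distribution $\mu_v$ at each vertex. Its source carries the empty word $\varnothing$, and its sink carries $\sigma*^{3^j-1}$. The graph $N_0(\sigma)$ is a single edge of weight $1$.

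For $j\ge1$, put $b=3^{j-1}$ and
$$\xi=\sigma*^{b-1},\qquad\zeta=\xi*^{b},\qquad\zeta_i=\zeta\,i*^{b-1}\quad(i=0,1).$$
Start from the eight arcs
$$\varnothing\to[\xi,\xi]\to[\xi,\zeta],\qquad [\xi,\zeta]\to[\xi,\zeta_i]\to[\zeta,\zeta_i]\to[\zeta_{1-i},\zeta_i]\quad(i=0,1).$$
The two branches end at the same sink and form a *hexagon*.

On each arc, one pattern $\psi$ is extended to $\psi\sigma'*^{b-1}$ for some $\sigma'\in\{0,1,*\}$. On the first arc this pattern carries all the mass. On the other arcs it carries half, and the other half stays fixed.

Replace each arc by a copy of $N_{j-1}(\sigma')$. At a vertex $v$ of the copy, the moving mass is distributed as a word from $\psi$ followed by an independent word from $\mu_v$. Halve the weights in the six copies on the hexagon. By induction, every nonempty word occurring in $N_j(\sigma)$ begins with a letter matching $\sigma$.

In $N_L(*)$, the weight of an edge is the probability that it lies on the random source-to-sink path that chooses a side of each hexagon by a fair coin. For a nested copy $\mathcal H$ of level $j$, let $\varphi_{\mathcal H}$ be the probability that this path traverses it.

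At every vertex of $\mathcal H$, the distribution has two parts. One part has mass $m_{\mathcal H}\ge2^{-L}$, and consists of a prefix pattern of length $n_{\mathcal H}$ followed by the copy's own distribution. We call its words *active*. The other part is the same at all vertices of $\mathcal H$, and we call its words *resting*.

The eight arcs multiply $\varphi m$ in total by $1+\frac12+6\cdot\frac14=3$. Hence
$$\sum_{\mathcal H\text{ of level }j}\varphi_{\mathcal H}m_{\mathcal H}=3^{L-j},\qquad\sum_{uv}w_{uv}W(\mu_u,\mu_v)\le3^L,\tag{8}$$
where the second statement follows from the case $j=0$.

For a copy of level $j\ge1$, let $v_{\mathcal H}$ be the first vertex $[\xi,\zeta]$ of its hexagon. These vertices are distinct for distinct copies.

**Lemma 6 (Forced jumps).** *If $f(v)\in\operatorname{supp}\mu_v$ for every vertex $v$ of $N_L(*)$, then*
$$\sum_{uv}w_{uv}\,d(f(u),f(v))\ge\sum_{j=1}^L\ \sum_{\mathcal H\text{ of level }j}3^{j-2}\varphi_{\mathcal H}\,\mathbf 1\{f(v_{\mathcal H})\text{ is active for }\mathcal H\}.$$

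Let $Z$ be the sum of all the coefficients $3^{j-2}\varphi_{\mathcal H}$. Define a distribution on the vertices by $\pi(v_{\mathcal H})=3^{j-2}\varphi_{\mathcal H}/Z$. Let $\chi(v_{\mathcal H},x)$ indicate that $x$ is active for $\mathcal H$, and set $\chi=0$ at all other vertices.

The right side in Lemma 6 equals $Z\,\mathbb E_{v\sim\pi}\chi(v,f(v))$. Put $p=\mathbb E_{v\sim\pi,\,x\sim\mu_v}\chi(v,x)$. The proof of Lemma 6 shows that active and resting words are distinct at $v_{\mathcal H}$. Therefore, by (8),
$$p\ge2^{-L},\qquad Zp=L\,3^{L-2}.$$
A labeling could escape Lemma 6 by avoiding active words. We prevent this by taking a product.

**The product instance.** Let $n=L^22^L$ and $\lambda_s=(4h)^{-s}$. The labels are the tuples in $T^n$. The parent of a tuple is obtained by deleting the last letter of its last nonempty coordinate $s$, and this edge has length $\lambda_s$. This defines a tree. If $x$ and $y$ first differ in coordinate $s$, their distance is
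$$d^*(x,y)=\lambda_sd(x_s,y_s)+\sum_{r>s}\lambda_r(|x_r|+|y_r|).$$
It follows that $d^*(x,y)\ge\lambda_rd(x_r,y_r)$ for every $r$. It also follows that $d^*(x,y)\le2\lambda_sd(x_s,y_s)$.

The vertices are the $n$-tuples $\mathbf v$ of vertices of $N_L(*)$. Changing coordinate $s$ along an edge $e$ gives an edge of weight $w_e\lambda_s^{-1}\prod_{r\ne s}\pi(v_r)$. If $x_s\notin\operatorname{supp}\mu_{v_s}$ for some $s$, set $c(\mathbf v,x)=Znp$. Otherwise set
$$c(\mathbf v,x)=Z\prod_s\pi(v_s)\cdot\Big(np-\sum_s\chi(v_s,x_s)\Big)_+ .$$

A labeling that violates a support condition costs at least $Znp$. Consider any other labeling $f$. Fix $s$ and all coordinates of $\mathbf v$ except the $s$-th. Then the coordinate $f_s$ is a labeling to which Lemma 6 applies. Averaging over the fixed coordinates and summing over $s$, the edge cost is at least
$$Z\ \mathbb E_{\mathbf v\sim\pi^n}\sum_s\chi(v_s,f_s(\mathbf v)).$$
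Adding the assignment costs gives $\mathrm{OPT}\ge Znp=nL3^{L-2}$.

For the relaxation, assign to $\mathbf v$ the product of the distributions $\mu_{v_s}$. Couple the unchanged coordinates identically across each edge. By (8), the edge cost is then at most $2n3^L$. Since $np\ge L^2$, the assignment cost is
$$Z\,\mathbb E\big(np-\mathrm{Bin}(n,p)\big)_+\le Z\sqrt{np}\le Znp/L=n3^{L-2}.$$
Hence $\mathrm{LP}\le19n3^{L-2}$, and the integrality gap is at least $L/19$.

The number of labels is at most $2^{(h+1)n}$, whose double logarithm is $O(L)$. For a given large $k$, take the largest $L$ that fits and add leaves of prohibitive assignment cost. ∎

#### A.3.1 Proof of Lemma 6

We first claim that an active word of $\mathcal H$ of length $n_{\mathcal H}+t$ is at distance at least $t$ from every resting word of $\mathcal H$.

The outermost copy has no resting words. Let $\mathcal H'$ be a copy on an arc of $\mathcal H$. Its active words are active for $\mathcal H$, and $n_{\mathcal H'}\ge n_{\mathcal H}$. So the claim is inherited for the resting words of $\mathcal H$.

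The new resting words form the fixed half of the arc. With lengths counted after the prefix of $\mathcal H$, the cases are as follows.

| Arc | Moving lengths | Fixed length | Distance at least |
|---|---|---|---|
| $[\xi,\xi]\to[\xi,\zeta]$ | $b+t$ | $b$ | $t$ |
| $[\xi,\zeta]\to[\xi,\zeta_i]$ | $2b+t$ | $b$ | $b$ |
| $[\xi,\zeta_i]\to[\zeta,\zeta_i]$ | $b+t$ | $3b$ | $b$ |
| $[\zeta,\zeta_i]\to[\zeta_{1-i},\zeta_i]$ | $2b+t$ | $3b$ | $b$ |

Here $0\le t\le b$. The first three rows follow from the lengths. In the last row, the fixed word has letter $i$ in position $2b+1$ and the moving word does not. This proves the claim.

Now let $\mathcal H$ have level $j$, and suppose that $f(v_{\mathcal H})$ is active. Take one path from $v_{\mathcal H}$ to the sink of $\mathcal H$ through each side of the hexagon. We show that some edge $uv$ on these paths has $d(f(u),f(v))\ge b$.

Suppose not. On the hexagon, active words have length at least $n_{\mathcal H}+b$. By the claim, the label remains active along both paths. By the last three rows of the table, it also never switches between the two halves. If it starts in $\zeta$, it therefore ends in $\zeta_i$ along side $i$. If it starts in $\xi$, it ends in $\zeta_{1-i}$. In either case, the label of the sink lies in both $\zeta_0$ and $\zeta_1$, which is impossible.

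Choose the two paths by fair coins. An edge $e$ of the hexagon is then used with probability $2w_e/\varphi_{\mathcal H}$. So the edges of $\mathcal H$ whose labels are at least $3^{j-1}$ apart have total weight at least $\varphi_{\mathcal H}/2$. Copies of the same level share no edges. The lemma now follows from the inequality
$$y\ge\tfrac23\sum_{j\ge1}3^{j-1}\mathbf 1\{y\ge3^{j-1}\},\qquad y\ge0.$$
∎

### A.4 Proof of Corollary 2

Root the tree and draw $U$ uniformly from $[0,\tau)$. Delete each edge whose endpoints have different values of $\lfloor(\mathrm{depth}+U)/\tau\rfloor$. Join the top node of every component to a new root by an edge of length $\tau$.

The resulting tree metric $d'$ satisfies $\min(d,\tau)\le d'\le4\tau$, and it equals $d$ within each component. Two nodes $x,y$ are separated with probability at most $d(x,y)/\tau$. Hence $\mathbb E\,d'\le5\min(d,\tau)$.

Apply Theorem 1 to $d'$, and bound its earthmover distance using a coupling that is optimal for $\min(d,\tau)$. The parameter $\beta$ grows only by a constant factor. ∎

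### A.5 Proof of Theorem 3

The upper bound is the general $O(\log k)$ bound recalled in Section 1.1. Hardness follows from the gap by Manokaran et al. (2008). It remains to prove the lower bound, and the two norms differ only by a constant factor.

Index $n=2^L$ points of the plane by the leaves of a complete binary tree. For each internal node $u$ of height $j\in\{1,\dots,L\}$, let $z_u$ range over the annulus $\mathcal A_j=\{z:10^j<\|z\|_2<2\cdot10^j\}$. Let $z_0$ range over $(0,1)^2$. For a leaf $a$, put
$$x_a=z_0+\sum_{u\text{ above }a}\pm z_u,$$
with sign $+$ when $a$ lies below the left child of $u$. The map $z\mapsto x$ is linear and invertible. Let $\Omega\subset\mathbb R^{2n}$ be the set of configurations obtained.

Round each $x_a$ down to the grid $\theta+\mathbb Z^2$, where $\theta\in[0,1)^2$. If the lowest common ancestor of $a$ and $a'$ has height $j$, then $\|x_a-x_{a'}\|_2>\frac{14}9\,10^j$. Their rounded positions are therefore at least $10^j$ apart. All rounded points lie in a grid of side $O(10^L)$, which we take as the label set.

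The vertices are the unordered sets $\mathcal S$ of $n$ rounded points that occur. A label costs $0$ if it belongs to $\mathcal S$, and is prohibitively expensive otherwise. Rounding divides $\mathbb R^{2n}$ into unit cubes. For each facet between two cubes that meets $\Omega$, join the corresponding sets by an edge. Its weight is the area of the facet inside $\Omega$, divided by $\operatorname{vol}\Omega$.

The total weight has mean $2n$ over a uniform $\theta$, so fix $\theta$ for which it is at most $2n$. The uniform distributions on adjacent sets are at earthmover distance at most $1/n$. Thus $\mathrm{LP}\le2$.

A labeling without prohibitive labels selects a leaf $a(x)$ for almost every $x\in\Omega$. Let $\chi_j(x)$ indicate that $a(x)$ lies below the left child of its ancestor of height $j$. Let $b_j$ be the total weight of the facets across which $\chi_j$ changes.

At every node $u$ of height $j$, exchange the two subtrees and negate $z_u$. This operation preserves $\Omega$, its measure, the unordered configuration, $z_0$, and all coordinates of height above $j$. It also flips $\chi_j$. Consequently, for uniform $x\in\Omega$, resampling all $z_u$ of height at most $j$ changes $\chi_j$ with probability exactly $1/2$.

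Now resample these coordinates one at a time. The $L^1$ Poincaré inequality on an annulus states that, for independent uniform $z,z'\in\mathcal A_i$ and any function $\chi$ of bounded variation,
$$\mathbb E|\chi(z)-\chi(z')|\le C\,10^i\,\frac{|D\chi|(\mathcal A_i)}{\operatorname{area}\mathcal A_i}.$$
Changing $z_u$ moves the points below $u$ at unit speed and leaves the others fixed. So, if $u$ has height $i$, resampling it changes $\chi_j$ with probability at most $C10^i$ times the part of $b_j$ due to points below $u$. Each leaf has one ancestor of each height. Summing over $u$ gives
$$\tfrac12\le C\,10^jb_j.$$

On a given facet, let $j$ be the largest index for which $\chi_j$ changes, if there is one. The two selected leaves then have their lowest common ancestor at height $j$. Their labels are therefore at distance at least $10^j\ge0.9\sum_{i\le j}10^i$. Hence
$$\mathrm{OPT}\ge0.9\sum_{j=1}^L10^jb_j=\Omega(L).$$
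Taking the largest $L$ for which the construction fits in $\{1,\dots,N\}^2$ gives a gap of $\Omega(\log k)$. ∎
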